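\documentclass[12pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}

\title[Wannier--Stark localization in two dimensions]{Wannier--Stark localization in two dimensions and the Floquet theorem for two frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
We prove that every periodic Hamiltonian on $\Z^2$ with exponentially decaying hopping, in any constant magnetic field, is localized by almost every constant electric field. It follows that every analytic two-frequency linear system with skew-Hermitian coefficients is reducible for almost every pair of frequencies. No smallness or genericity is assumed.
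\end{abstract}
\maketitle

\section{Introduction}

Floquet's theorem reduces a linear differential equation with periodic coefficients to one with constant coefficients. How much of it survives for quasiperiodic coefficients is an old problem. The first case is the system
\begin{equation}\label{ode}
i\psi'(t)=A(\theta+t\omega)\psi(t),\qquad \psi(t)\in\C^m,
\end{equation}
where $\omega\in\R^2$ and $A$ is a real analytic function on $\T^2=\R^2/2\pi\Z^2$ with values in Hermitian matrices. It is called \emph{reducible} if there are an analytic $\Phi:\T^2\to U(m)$ and a constant Hermitian matrix $A_0$ such that $\Phi(\theta+t\omega)e^{-itA_0}$ is a fundamental solution for every $\theta$.

For systems close to constants, KAM theory gives reducibility for almost every member of suitable one-parameter families, see Eliasson \cite{El92}, Krikorian \cite{Kr99} and Hou--You \cite{HY}. Far from constants the main tool has been renormalization of the Poincar\'e map \cite{Ry,Kr01}. The basic global result is due to Krikorian.

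\begin{theorem}[\cite{Kr01}]\label{krik}
For almost every rotation of the circle, the reducible cocycles over it are dense in $C^\infty(\T,SU(2))$.
\end{theorem}

Karaliolios \cite{Ka} extended this to other compact groups, and Hou, Pan and Zhou \cite{HPZ} classified analytic $SO(3)$ cocycles. Density, however, does not decide what happens to a \emph{given} system. At a fixed Diophantine frequency, non-reducible systems are topologically generic even near constants \cite{El02}.

Whether a given, strongly driven system obeys the Floquet theorem at typical frequencies has been debated since the numerical work \cite{PDG}. Blekher, Jauslin and Lebowitz \cite{BJL} proved pure point spectrum for weakly driven two-level systems and constructed examples with continuous spectrum. Martin, Refael and Halperin \cite{MRH} found a regime of steady energy transfer between the two drives, and it was argued in \cite{CMC} that this transfer generically stops in the end. As far as we know, the question has remained open even for $m=2$.

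In Fourier variables, the quasienergy operator $-i\omega\cdot\partial_\theta+A(\theta)$ describes a particle in a two-dimensional crystal with $m$ bands, placed in the constant electric field $\omega$. Reducibility means that the field localizes the particle. On $\Z$ such Wannier--Stark localization is elementary, since the potential is confining. On $\Z^2$ the particle may escape along an equipotential line. It does drift there for a very long time if the field is weak and a band has nonzero Chern number. For the square lattice in a magnetic field, eventual localization at irrational directions of the electric field was predicted in \cite{KCM}. The closest results without a small parameter that we know concern special one-dimensional models. Cedzich and Werner \cite{CW} proved localization of the electric quantum walk for almost every field, by computing the Lyapunov exponent of its $2\times2$ transfer matrices. See also \cite{SW} for an all-coupling result on a kicked rotor model.

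Here we prove localization for \emph{every} two-dimensional lattice crystal, every magnetic flux, and almost every electric field, see Theorem \ref{mainthm}. In particular, every system \eqref{ode} is reducible for almost every $\omega$.

We start from an idea of Jitomirskaya and Liu \cite{JL}. For long range operators on $\Z$, they showed that a single box with a decaying Green's function blocks transport through the much larger region containing it, so that no transfer matrices are needed. A box does not separate the plane, but a vertical slab does. In an electric field a slab has finitely many eigenvalues per unit energy, and so behaves like a finite box. In \cite{JL} the good box is supplied by Bourgain's large coupling estimates. We have no large parameter, and most of our work goes into finding good slabs. We show that they exist as soon as the motion is not ballistic. We then rule out ballistic motion by a sum rule in the field.

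We turn to the precise statements. Let $H$ be a self-adjoint operator on $\ell^2(\Z^2;\C^m)$ whose $m\times m$ blocks satisfy
\begin{equation}\label{decay}
\|H(x,y)\|\leq C_0e^{-a|x-y|},\qquad |x|=|x_1|+|x_2|,
\end{equation}
for some $a,C_0>0$. We call $H$ a \emph{crystal} if it commutes with two operators of the form
\begin{equation*}
(S_j\psi)(x)=e^{i\chi_j(x)}\psi(x-e_j),\qquad j=1,2,
\end{equation*}
where $\chi_1,\chi_2$ are real functions. Periodic operators correspond to $\chi_j=0$, with $m$ the number of orbitals in a cell. Magnetic translations with any flux, rational or not, are also of this form. For $F\in\R^2$ let
\begin{equation}\label{stark}
K=H+F_1X_1+F_2X_2,
\end{equation}
where $X_j$ is multiplication by $x_j$. Writing $\|\cdot\|_2$ for the Hilbert--Schmidt norm, put
\begin{equation*}
\langle|X|^p\rangle(t)=\sum_{x\in\Z^2}|x|^p\,\|e^{-itK}(x,0)\|_2^2 .
\end{equation*}
A number $\alpha$ is Diophantine if $\dist(k\alpha,\Z)\geq\tau k^{-\kappa}$ for some $\tau,\kappa>0$ and all integers $k\geq1$. The barrier argument gives the following alternative.

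\begin{theorem}\label{dich}
Let $H$ be a crystal, and let $F_2\neq0$ and $F_1/F_2$ be Diophantine. Then either
\begin{equation*}
\liminf_{t\to\infty}t^{-2}\langle|X|^2\rangle(t)>0,
\end{equation*}
or there is $\delta>0$ such that $\langle|X|^p\rangle(t)\leq C_p(\ln t)^{p/\delta}$ for all $p>0$ and $t\geq2$.
\end{theorem}

The first possibility is exceptional.

\begin{theorem}\label{nobal}
Let $H$ be a crystal and $F_2\neq0$. Then $\langle|X|^2\rangle(t)=o(t^2)$ for almost every $F_1\in\R$.
\end{theorem}

We can now state the main result. Write $S^k=S_1^{k_1}S_2^{k_2}$ for $k\in\Z^2$.

\begin{theorem}\label{mainthm}
Let $H$ be a crystal and $F_2\neq0$. For almost every $F_1\in\R$, the operator $K$ has exponentially decaying eigenfunctions $\varphi_1,\dots,\varphi_m$, with eigenvalues $E_1,\dots,E_m$, such that
\begin{equation*}
\{S^k\varphi_j:\ k\in\Z^2,\ 1\leq j\leq m\}
\end{equation*}
is an orthonormal basis of eigenfunctions, with eigenvalues $E_j+k\cdot F$. Moreover, for some $C,\gamma>0$,
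\begin{equation}\label{dl}
\sup_{t\in\R}\|e^{-itK}(x,y)\|\leq Ce^{-\gamma|x-y|},\qquad x,y\in\Z^2 .
\end{equation}
\end{theorem}

\begin{corollary}\label{floquet}
Let $A$ be any real analytic function on $\T^2$ with values in Hermitian $m\times m$ matrices. For every $\omega_2\neq0$ and almost every $\omega_1$, the system \eqref{ode} is reducible. In particular, all its solutions are quasiperiodic.
\end{corollary}

\begin{corollary}\label{hof}
For every flux $\beta\in\R$ and almost every $F\in\R^2$, the operator
\begin{align*}
(K\psi)(x)={}&\psi(x+e_1)+\psi(x-e_1)\\
&+e^{i\beta x_1}\psi(x+e_2)+e^{-i\beta x_1}\psi(x-e_2)+(F\cdot x)\psi(x)
\end{align*}
on $\ell^2(\Z^2)$ has simple pure point spectrum with exponentially decaying eigenfunctions, and \eqref{dl} holds.
\end{corollary}

\begin{remark}
No arithmetic condition independent of $A$ can replace ``almost every''. Given $\omega$, take an analytic projection $P(\theta)$ with nonzero Chern number and put $A=i[\omega\cdot\partial_\theta P,P]$. At this particular $\omega$ the motion is ballistic \cite{CMC}.
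\end{remark}

\begin{remark}
The proof gives no estimate of $\gamma$. It also does not give localization on $\Z^d$, or reducibility with $d$ frequencies, for $d\geq3$, where a slab has infinitely many states per unit energy.
\end{remark}

\section{Proof of Theorem \ref{dich}}

For nearest neighbor operators on $\Z$, Kotani theory \cite{Ko} turns the absence of absolutely continuous spectrum into a positive Lyapunov exponent. We need a substitute that uses only the resolvent. We attach to each slab a transmission coefficient whose logarithm, averaged in the energy, is subadditive up to a constant. It then suffices to make this coefficient small at one scale, and vanishing of the velocity does that.

If an operator $B$ commutes with $S_1,S_2$ up to scalar phases, then $\|B(x,y)\|_2$ depends only on $x-y$. Since
\begin{equation}\label{cov}
S_j^*KS_j=K+F_j,
\end{equation}
this applies to $e^{-itK}$, and the moments are even in $t$. Dividing $K$ by $F_2$, we may therefore assume in the proofs of all three theorems that
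\begin{equation*}
F=(\alpha,1).
\end{equation*}
Positive constants $C,c$ may depend on $H$ and $\alpha$. We denote by $\delta_x$ the embedding of $\C^m$ at the site $x$.

The operator $v=i[H,X_1]$ is bounded, and
\begin{equation}\label{heis}
e^{itK}X_1e^{-itK}=X_1+tv_t,\qquad v_t=\frac1t\int_0^te^{isK}ve^{-isK}ds .
\end{equation}
For systems \eqref{ode}, the limit in the next lemma corresponds to the degree of the cocycle \cite{Fr,Kr01}.

\begin{lemma}\label{vel}
As $t\to\infty$, $v_t$ converges strongly to a bounded self-adjoint operator $v_\infty$ commuting with $S_1,S_2$, and $\Tr v_\infty(0,0)=0$. For every integer $k\geq1$,
\begin{equation}\label{transv}
\sup_t\|(\alpha X_1+X_2)^ke^{-itK}\delta_0\|_2<\infty .
\end{equation}
The quantity $t^{-2}\langle|X|^2\rangle(t)$ tends to zero if $v_\infty=0$, and has positive lower limit otherwise.
\end{lemma}

\begin{proof}
Give the bounded operators commuting with $S_1,S_2$ the inner product $\Tr (B^*B')(0,0)$, with norm $\|B\delta_0\|_2$. By the observation preceding \eqref{cov},
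\begin{equation*}
\|Be^{-isK}\delta_0\|_2=\|e^{isK}B^*\delta_0\|_2=\|B^*\delta_0\|_2=\|B\delta_0\|_2 .
\end{equation*}
So $B\mapsto e^{isK}Be^{-isK}$ is a group of isometries fixing the identity. In particular, $\Tr v_t(0,0)=\Tr v(0,0)=0$. The mean ergodic theorem, applied to $v_1$ and the time one map, shows that $v_t\delta_0$ converges. Strong convergence follows, because the $v_t$ are uniformly bounded and commute with $S_1,S_2$.

All iterated commutators of $H$ with $\alpha X_1+X_2$ are bounded by \eqref{decay}. Hence $K^k$ and $(\alpha X_1+X_2)^k$ have equivalent graph norms, which gives \eqref{transv}. The last claim follows from \eqref{transv} and $\|X_1e^{-itK}\delta_0\|_2=t\|v_t\delta_0\|_2$.
\end{proof}

For $I\subset\Z$, let $R_I$ be the projection onto the slab $I\times\Z$. We use the abbreviations $R_n$, $R_{<b}$ and $R_{\geq b}$ for a column and for half-planes. Let $K_I$ be the restriction of $K$ to the slab and let $G_I(z)=(K_I-z)^{-1}$, extended by zero. Put
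\begin{equation*}
g_I(n,n')=\|R_nG_I(z)R_{n'}\| .
\end{equation*}
By \eqref{decay},
\begin{equation}\label{col}
\|R_nHR_{n'}\|\leq Ce^{-a|n-n'|}.
\end{equation}
If $I$ is finite and $B$ is a bounded operator on the slab commuting with $S_2$, let
\begin{equation*}
\|B\|_*^2=\sum_{n\in I}\|B\delta_{(n,0)}\|_2^2 .
\end{equation*}
This is the Hilbert--Schmidt norm per unit height, and $\|B^*\|_*=\|B\|_*$. The next estimate is a version of the weak $L^1$ bound used in \cite{AENSS}.

\begin{lemma}\label{apriori}
Let $I$ be a finite interval. The spectrum of $K_I$ is invariant under integer shifts and has exactly $m|I|$ points in $[0,1)$, counted with multiplicity. If $B,B'$ commute with $S_2$, then
\begin{equation}\label{kolm}
\int_0^1\|BG_I(E)B'\|^{1/2}dE\leq(\|B\|\|B'\|)^{1/2}+C(\|B\|_*\|B'\|_*)^{1/2},
\end{equation}
with $C$ independent of $I$. In particular, $\int_0^1g_I(n,n')^{1/2}dE\leq C$.
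\end{lemma}

\begin{proof}
Let $\Pi_j$ be the spectral projection of $K_I$ on $[j,j+1)$. By \eqref{cov}, $S_2^{-k}\Pi_jS_2^k=\Pi_{j-k}$. Therefore
\begin{equation*}
\|B\Pi_j\|_2^2=\sum_{n\in I}\sum_{k\in\Z}\|\Pi_jS_2^kB^*\delta_{(n,0)}\|_2^2=\|B\|_*^2 .
\end{equation*}
Taking $B=R_I$ gives the number of eigenvalues.

The spectrum outside $[-1,2)$ contributes at most $\|B\|\|B'\|$ to the norm of $BG_I(E)B'$. The remaining part is a finite sum $f(E)=\sum_jc_j/(\lambda_j-E)$ with rank one operators $c_j$. By the Cauchy--Schwarz inequality, $\sum_j\|c_j\|_2\leq3\|B\|_*\|B'\|_*$.

For $w_j\geq0$, Boole's identity says that the set where $|\sum_jw_j/(\lambda_j-E)|>s$ has measure $2s^{-1}\sum_jw_j$. Hence, for any complex $w_j$,
\begin{equation*}
\int_0^1\Big|\sum_j\frac{w_j}{\lambda_j-E}\Big|^{1/2}dE\leq C\Big(\sum_j|w_j|\Big)^{1/2}.
\end{equation*}
Take $w_j=\langle\xi,c_j\rangle$, where $\xi$ is a standard complex Gaussian vector in the span of the $c_j$ with the Hilbert--Schmidt inner product. Averaging over $\xi$ gives $\int_0^1\|f\|_2^{1/2}dE\leq C(\sum_j\|c_j\|_2)^{1/2}$, and \eqref{kolm} follows. Finally, $\|R_n\|_*^2=m$.
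\end{proof}

For an operator $B$ on a slab of finite width, and a finite interval $I$, define
\begin{equation*}
W(B)=\sum_{n,n'}e^{a(n-n')}\|R_nBR_{n'}\|,\qquad
\mu_I(z)=e^{-a|I|}\big(1+W(G_I(z))\big).
\end{equation*}
There is no absolute value in the exponent. For $I=[b,b')$ we have
\begin{equation}\label{mu}
\mu_I=e^{-a|I|}+\sum_{n,n'\in I}e^{-a(b'-n)}g_I(n,n')e^{-a(n'-b)} ,
\end{equation}
so $\mu_I$ measures transmission from the left side of the slab to the right side. By \eqref{mu} and \eqref{cov},
\begin{gather}
e^{-a|I|}\leq\mu_I\leq1+C\|G_I\|,\label{triv}\\
\mu_I(z+1)=\mu_I(z),\qquad \mu_{I+n}(z)=\mu_I(z-n\alpha).\label{mucov}
\end{gather}

\begin{lemma}\label{glue}
Let $I$ be the union of two adjacent finite intervals, with $I_1$ to the left of $I_2$. Put
\begin{equation*}
Z=\sum_{n\in I_1,\,n'\in I_2}e^{-a|n-n'|}g_I(n,n').
\end{equation*}
Whenever $G_I$, $G_{I_1}$ and $G_{I_2}$ exist,
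\begin{align}
e^{-a|I_1|}W(R_{I_1}G_I)&\leq C(1+Z)\mu_{I_1},\label{glue1}\\
\mu_I&\leq C(1+Z)\mu_{I_1}\mu_{I_2}.\label{glue2}
\end{align}
Moreover, $Z\leq C\|G_I\|$ and $\int_0^1Z^{1/2}dE\leq C$.
\end{lemma}

\begin{proof}
Let $G^{jk}=R_{I_j}G_IR_{I_k}$, so that $Z=W(G^{12})$. The resolvent identity gives
\begin{gather*}
G^{11}=G_{I_1}-G^{12}HG_{I_1},\qquad G^{22}=G_{I_2}-G_{I_2}HG^{12},\\
G^{21}=-G_{I_2}HG^{11}.
\end{gather*}
By \eqref{col}, $W(BHB')\leq CW(B)W(B')$. Hence
\begin{equation*}
W(G^{jj})\leq(1+CZ)W(G_{I_j}),\quad W(G^{21})\leq C(1+Z)W(G_{I_1})W(G_{I_2}).
\end{equation*}
Adding the blocks gives \eqref{glue1} and \eqref{glue2}. The bounds on $Z$ follow from Lemma \ref{apriori} and $\sum_{n\in I_1,n'\in I_2}e^{-a|n-n'|/2}\leq C$.
\end{proof}

\begin{lemma}\label{exponent}
If $v_\infty=0$, there is $\gamma_0>0$ such that for all large $L$,
\begin{equation*}
h_L:=\int_0^1\ln\mu_{[0,L)}(E)\,dE\leq-\gamma_0L .
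\end{equation*}
\end{lemma}

\begin{proof}
By \eqref{mucov} and Lemma \ref{glue}, $h_{L+L'}\leq h_L+h_{L'}+C$. Thus $h_L+C$ is subadditive, and it is enough to prove that $h_L\to-\infty$.

Fix $t\geq1$, and let $I=[0,L)$ and $G=G_I(E)$. On the slab, define
\begin{equation*}
Y=\frac1t\int_0^te^{isK_I}X_1e^{-isK_I}ds,\qquad
w=\frac1t\int_0^te^{isK_I}R_IvR_Ie^{-isK_I}ds .
\end{equation*}
Then $\|Y-X_1\|\leq t\|v\|$, $\|w\|\leq\|v\|$ and $i[K_I,Y]=w$. The last identity gives $[G,Y]=iGwG$. Since $R_n[G,X_1]R_{n'}=(n'-n)R_nGR_{n'}$, we get
\begin{equation}\label{comm}
|n-n'|\,g_I(n,n')\leq\|R_nG\|\,\|wGR_{n'}\|+Ct\big(\|R_nG\|+\|GR_{n'}\|\big).
\end{equation}
The operator $w$ commutes with $S_2$, and $\|R_I\|_*^2=mL$. So by \eqref{kolm},
\begin{equation*}
\int_0^1\|R_nG\|^{1/2}dE\leq CL^{1/4},\qquad
\int_0^1\|wGR_{n'}\|^{1/2}dE\leq C\big(1+\|w\|_*^{1/2}\big).
\end{equation*}
Raise \eqref{comm} to the power $1/4$ and use the Cauchy--Schwarz inequality. For $|n-n'|\geq L/2$ this yields
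\begin{equation}\label{far}
\int_0^1g_I(n,n')^{1/4}dE\leq C\big(L^{-1}\|w\|_*^2\big)^{1/8}+Ct^{1/4}L^{-1/8}.
\end{equation}

When a sequence of regions exhausts $\Z^2$, the restricted evolutions converge strongly to $e^{-isK}$, as one sees from the Dyson series in $H$. Translating by $S_1^{-n}$, we conclude that $\|w\delta_{(n,0)}\|_2\to\|v_t\delta_0\|_2$ as $\dist(n,\Z\setminus I)\to\infty$. Hence $L^{-1}\|w\|_*^2\to\|v_t\delta_0\|_2^2$ as $L\to\infty$. This limit is arbitrarily small for large $t$, because $v_\infty=0$. Therefore the left side of \eqref{far} tends to zero as $L\to\infty$, uniformly in $|n-n'|\geq L/2$.

By \eqref{mu},
\begin{equation*}
\int_0^1\mu_I^{1/4}dE\leq e^{-aL/4}+\sum_{n,n'\in I}e^{-a(L-n+n')/4}\int_0^1g_I(n,n')^{1/4}dE .
\end{equation*}
The weights have a bounded sum, and the terms with $|n-n'|<L/2$ contribute at most $CL^2e^{-aL/8}$. So the left side tends to zero, and $h_L\to-\infty$ by Jensen's inequality.
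\end{proof}

We now pass from the average to every energy. Given $c_0>0$, call an interval $J$ of length $\ell$ \emph{$E$-good} if
\begin{equation*}
\mu_J(E+i\eta)\leq e^{-c_0\ell}\qquad\text{for all }0\leq\eta\leq\ell^{-2}.
\end{equation*}

\begin{lemma}\label{good}
Let $\alpha$ be Diophantine and $v_\infty=0$. There are $c_0,\rho>0$ and an integer $D$ with the following property. For large $\ell$, all $M\geq\ell^D$, all $E\in\R$ and all $b\in\Z$, at least $\rho M/2$ of the intervals
\begin{equation*}
[b+j\ell,\,b+(j+1)\ell),\qquad 0\leq j<M,
\end{equation*}
are $E$-good.
\end{lemma}

\begin{proof}
Write $\mu=\mu_{[0,\ell)}$ and $\mathcal E=\{E\in[0,1):\ln\mu(E)\leq-\gamma_0\ell/2\}$. By \eqref{triv} and Lemma \ref{exponent},
\begin{equation*}
-\gamma_0\ell\geq h_\ell\geq-a\ell|\mathcal E|-\gamma_0\ell/2 .
\end{equation*}
So $|\mathcal E|\geq3\rho$ with $\rho=\gamma_0/(6a)$.

Divide $[0,1)$ into $\ell^2$ equal arcs. Discard those whose centers are within $5\ell^{-2}$ of the spectrum of $K_{[0,\ell)}$. By Lemma \ref{apriori}, their total length is at most $C/\ell\leq\rho$. Discard also those in which $\mathcal E$ has relative measure less than $\rho$. At least $\rho\ell^2$ arcs remain.

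Let $E_0$ be the center of a remaining arc. The function $\mu$ is a finite sum of norms of analytic functions, so its logarithm is subharmonic. By \eqref{triv}, for a suitable $C$ the function
\begin{equation*}
h(\zeta)=\ln\mu(E_0+\ell^{-2}\zeta)-\ln(C\ell^2)
\end{equation*}
is subharmonic and nonpositive in $|\zeta|<4$. Any such function satisfies
\begin{equation}\label{harn}
\int_{-1}^1|h(s)|\,ds\leq C|h(\zeta)|,\qquad|\zeta|\leq2 .
\end{equation}
Indeed, by the Riesz representation it is enough to check this for positive harmonic functions and for Green's functions of the disc. For the former, and for Green's functions with pole outside $|\zeta|\leq3$, it is Harnack's inequality. For the other poles the left side is bounded above and the right side is bounded below.

In our case the left side of \eqref{harn} is at least $\rho\gamma_0\ell/2$. Hence, for a suitable $c_0$ and large $\ell$, the interval $[0,\ell)$ is $E$-good for every $E$ in a remaining arc.

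By \eqref{mucov}, it remains to count the $j<M$ for which $E-(b+j\ell)\alpha$ falls in a remaining arc modulo one. By the Erd\H{o}s--Tur\'an inequality \cite{KN}, the discrepancy of these $M$ points is at most
\begin{equation*}
C\ell^{-3}+C\sum_{k=1}^{\ell^3}\frac1{kM\dist(k\ell\alpha,\Z)}\leq C\ell^{-3}+\frac{C\ell^{4\kappa+3}}M .
\end{equation*}
For $D\geq4\kappa+6$ this is at most $C\ell^{-3}$, so each arc receives at least $M/(2\ell^2)$ points.
\end{proof}

The reflection $x_1\mapsto-x_1$ takes crystals to crystals, replaces $\alpha$ by $-\alpha$, and preserves the condition $v_\infty=0$. So the lemmas above also hold for transmission from right to left.

\begin{proof}[\bf Proof of Theorem \ref{dich}]
By Lemma \ref{vel}, we may assume $v_\infty=0$. As in \cite{JL}, one good slab will be enough. Let $N$ be large and $t\geq2$, and put
\begin{equation*}
\ell=\lfloor(N/4)^{1/(D+1)}\rfloor,\qquad\eta=\min(t^{-1},\ell^{-2}),\qquad z=E+i\eta .
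\end{equation*}
For every $E$, Lemma \ref{good} gives an $E$-good interval $J=[b,b')\subset[N/2,N)$ of length $\ell$. Let $G=(K-z)^{-1}$ and $G_+=G_{[b,\infty)}(z)$. The resolvent identity, used at $b$ and then at $b'$, gives
\begin{equation*}
R_{\geq b'}GR_{<b}=-R_{\geq b'}G_+R_{\geq b'}\,(H-HG_JH)\,R_{<b}GR_{<b}.
\end{equation*}
By \eqref{col} and \eqref{mu}, $\|R_{\geq b'}(H-HG_JH)R_{<b}\|\leq C\mu_J(z)$. The function $\phi=(K-2i)^2\delta_0$ decays exponentially. Hence, uniformly in $E$,
\begin{equation*}
\|R_{\geq N}G\phi\|_2\leq C\eta^{-2}e^{-c_0\ell}+C\eta^{-1}e^{-cN}.
\end{equation*}
By the residue theorem,
\begin{equation*}
e^{-itK}\delta_0=\frac1{2\pi i}\int_{\Im z=\eta}\frac{e^{-itz}}{(z-2i)^2}\,G(z)\phi\,dz .
\end{equation*}
Since $t\eta\leq1$, we obtain $\|R_{\geq N}e^{-itK}\delta_0\|_2\leq Ct^2e^{-N^\delta}$ with $\delta=1/(D+2)$. By reflection the same bound holds on the left. Splitting the sum at $|x_1|=(C\ln t)^{1/\delta}$ gives
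\begin{equation*}
\sum_x|x_1|^p\|e^{-itK}(x,0)\|_2^2\leq C_p(\ln t)^{p/\delta}.
\end{equation*}
Since $|x|\leq C(|x_1|+|\alpha x_1+x_2|)$, the theorem follows from \eqref{transv}.
\end{proof}

\section{Proof of Theorem \ref{nobal}}

Fill the left half-plane with fermions, and consider the amplitude that it is still full at time $t$. If the motion is ballistic, then a number of particles of order $t$, per unit length of the boundary, leave with probability close to one. The amplitude per unit length then decays faster than exponentially in $t$. Analyticity in $\alpha$ forbids this on a set of positive measure.

Let $\Lambda_M=[-M,M)^2\cap\Z^2$, and let $H^M$ and $K^M$ be the restrictions of $H$ and $K$ to $\Lambda_M$. Let $P_M$ be the projection onto $\Lambda_M\cap\{x_1<0\}$, and put
\begin{equation*}
U=P_Me^{-itK^M}P_M ,
\end{equation*}
regarded as a matrix on the range of $P_M$. It is a contraction.

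The next lemma is a subharmonicity argument in the manner of Herman \cite{He}. It has the form of the sum rule inequality of \cite{DK}. Denisov \cite{De} used inequalities of this kind for evolution equations with a parameter in front of the free generator.

\begin{lemma}\label{sumrule}
There is $C$, depending only on $H$, such that
\begin{equation*}
\int_\R-\ln|\det U|\,d\alpha\leq CtM\qquad\text{for all }t>0,\ M\geq1.
\end{equation*}
\end{lemma}

\begin{proof}
Let $r$ be the rank of $P_M$. We work in the $r$-th exterior power of $\ell^2(\Lambda_M;\C^m)$, and write $d\Gamma(B)$ for the sum of the actions of $B$ on the $r$ factors. Let $\Omega$ be the wedge product of the standard basis vectors with $x_1<0$. Then
\begin{equation*}
\det U=\langle\Omega,e^{-it\,d\Gamma(K^M)}\Omega\rangle .
\end{equation*}
Subtract from $d\Gamma(X_1)$ and $d\Gamma(H^M+X_2)$ their expectations in $\Omega$, and call the results $\mathcal N$ and $\mathcal H$. Among wedge products of $r$ standard basis vectors, $\Omega$ is the only one that minimizes the sum of the coordinates $x_1$. So $\mathcal N\Omega=0$ and $\mathcal N\geq1$ on $\Omega^\perp$. The vector $\xi=\mathcal H\Omega$ is orthogonal to $\Omega$, and by \eqref{decay},
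\begin{equation*}
\|\xi\|^2=\|(1-P_M)H^MP_M\|_2^2\leq CM .
\end{equation*}

The function $f(\alpha)=\langle\Omega,e^{-it(\alpha\mathcal N+\mathcal H)}\Omega\rangle$ is entire. It satisfies $|f|\leq1$ for $\Im\alpha\leq0$, and $|f|=|\det U|$ on $\R$. For $\eta>0$ and $s\geq0$ write
\begin{equation*}
e^{-s(\eta\mathcal N+i\mathcal H)}\Omega=f_s\Omega+\phi_s,\qquad\phi_s\perp\Omega .
\end{equation*}
Then $|f_s|\leq1$. If $\mathcal H^\perp$ is the compression of $\mathcal H$ to $\Omega^\perp$, we have
\begin{equation*}
\phi_s'=-(\eta\mathcal N+i\mathcal H^\perp)\phi_s-if_s\xi,\qquad f_s'=-i\langle\xi,\phi_s\rangle .
\end{equation*}
The first equation gives $\|\phi_s\|\leq\|\xi\|/\eta$. The second then gives $|f(-i\eta)-1|\leq t\|\xi\|^2/\eta$. By the Poisson inequality for bounded analytic functions, for large $\eta$,
\begin{equation*}
\int_\R\frac{\eta^2}{\alpha^2+\eta^2}\big(-\ln|f(\alpha)|\big)d\alpha\leq-\pi\eta\ln\Big(1-\frac{t\|\xi\|^2}\eta\Big).
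\end{equation*}
Let $\eta\to\infty$ and use monotone convergence.
\end{proof}

\begin{lemma}\label{ballistic}
If $v_\infty\neq0$, then
\begin{equation}\label{infinite}
\liminf_{t\to\infty}\ \liminf_{M\to\infty}\ \frac{-\ln|\det U|}{tM}=\infty .
\end{equation}
\end{lemma}

\begin{proof}
If $v_\infty\leq0$, then $\Tr v_\infty(0,0)=0$ forces $v_\infty\delta_0=0$, hence $v_\infty=0$. So for some $\sigma>0$ the spectral projection $Q$ of $v_\infty$ on $[2\sigma,\infty)$ is nonzero. It commutes with $S_1,S_2$, so $q=\|Q\delta_0\|_2^2>0$.

By Lemma \ref{vel}, $t^{-1}X_1+v_t\to v_\infty$ on finitely supported vectors, and therefore in the strong resolvent sense. Let $\chi:\R\to[0,1]$ be continuous, equal to $1$ on $(-\infty,\sigma]$ and to $0$ on $[2\sigma,\infty)$. By \eqref{heis},
\begin{equation}\label{leave}
\|R_{<\sigma t}e^{-itK}Q\delta_0\|_2\leq\|\chi(t^{-1}X_1+v_t)Q\delta_0\|_2\to\|\chi(v_\infty)Q\delta_0\|_2=0 .
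\end{equation}

Let $\Pi$ be the projection onto the sites with $-\sigma t\leq x_1<0$ and $|x_2|\leq M/2$. Put $B=P_MQ\Pi QP_M$, so that $0\leq B\leq1$. For $\lambda>1$ and $s>0$ we have $\ln s\leq\lambda s-\ln\lambda$. Since $\ln(U^*U)\leq0$, it follows that
\begin{equation}\label{jensen}
2\ln|\det U|\leq\Tr\big(B\ln(U^*U)\big)\leq\lambda\Tr(BU^*U)-\ln\lambda\,\Tr B .
\end{equation}
If $\det U=0$, the inequality between the outer terms is trivial.

The traces $\Tr B$ and $\Tr(BU^*U)$ are the sums of $\|P_MQ\delta_x\|_2^2$ and of $\|UP_MQ\delta_x\|_2^2$ over the sites of $\Pi$. Translate each such site $x=(-j,x_2)$ to the origin. For fixed $t$, the boxes $\Lambda_M-x$ exhaust $\Z^2$ uniformly in $x$ as $M\to\infty$. Hence
\begin{align*}
\frac1M\Tr B&\to\sum_{1\leq j\leq\sigma t}\|R_{<j}Q\delta_0\|_2^2,\\
\frac1M\Tr(BU^*U)&\to\sum_{1\leq j\leq\sigma t}\|R_{<j}e^{-itK}R_{<j}Q\delta_0\|_2^2 .
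\end{align*}
Since $\|R_{\geq j}Q\delta_0\|_2\to0$ as $j\to\infty$, the first sum is $\sigma qt+o(t)$. For the same reason and by \eqref{leave}, the second sum is $o(t)$. By \eqref{jensen}, the left side of \eqref{infinite} is at least $\frac12\sigma q\ln\lambda$, and $\lambda$ is arbitrary.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{nobal}]
Let $t$ run through the integers. By Lemma \ref{sumrule} and Fatou's lemma, the left side of \eqref{infinite} is integrable in $\alpha$. So it is finite almost everywhere, and $v_\infty=0$ for almost every $\alpha$ by Lemma \ref{ballistic}. Now apply Lemma \ref{vel}.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}

Away from resonances, the good slabs of Lemma \ref{good} can be glued together to give exponential decay. We then remove double resonances by varying the frequency, as in Bourgain--Goldstein \cite{BG}. Here this step is elementary, because the eigenvalues of disjoint slabs move with different speeds.

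By a \emph{solution} at energy $E$ we mean a polynomially bounded $u:\Z^2\to\C^m$ that satisfies $Ku=Eu$ at every site. Write $u_n=R_nu$. The following standard facts are proved in the appendix.

\begin{lemma}\label{shnol}
\begin{enumerate}
\item[(a)] A nonzero solution exists for almost every $E$ with respect to the spectral measure of any standard basis vector.
\item[(b)] For every solution, the $\ell^2$ norms $\|u_n\|$ and $\|X_2u_n\|$ are finite and polynomially bounded in $n$.
\item[(c)] Every bounded solution satisfies $|u(x)|\leq C_ue^{-c|\alpha x_1+x_2|}$.
\end{enumerate}
\end{lemma}

For a finite interval $I$, let $\Sigma_I$ be the union of the spectra of $K_J$ over all subintervals $J\subset I$.

\begin{lemma}\label{nonres}
Let $\alpha$ be Diophantine and $v_\infty=0$. There is $c_1>0$ such that the following holds for large $N$. Suppose $|I|\leq3N$ and $\dist(E,\Sigma_I)\geq N^{-10}$. If $u$ is a solution at energy $E$ and $\dist(n,\Z\setminus I)\geq N/2$, then
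\begin{equation}\label{poisson}
\|u_n\|\leq e^{-c_1N}\sum_{j\notin I}e^{-a\dist(j,I)}\|u_j\| .
\end{equation}
\end{lemma}

\begin{proof}
Let $b$ be the left endpoint of $I$, let $I_1=[b,n]$, and let $L=|I_1|\geq N/2$. Put $\ell=\lfloor L^{1/(D+1)}\rfloor$ and $M=\lfloor L/\ell\rfloor\geq\ell^D$. Cut $I_1$ into $M$ intervals of length $\ell$ and at most one shorter interval. By Lemma \ref{good}, at least $\rho M/2$ of the pieces are $E$-good. Every subinterval $J\subset I$ has $\|G_J(E)\|\leq N^{10}$. So \eqref{triv} and repeated use of \eqref{glue2} give
\begin{equation}\label{long}
\mu_{I_1}(E)\leq(CN^{10})^{2M+1}e^{-c_0\rho\ell M/2}\leq e^{-cN}.
\end{equation}

By Lemma \ref{shnol}(b), $R_Iu$ lies in the domain of $K_I$. Therefore
\begin{equation*}
u_n=-R_nG_I(E)H(1-R_I)u .
\end{equation*}
By \eqref{col}, the columns $j<b$ contribute at most
\begin{equation*}
C\Big(\sum_{n'\in I}g_I(n,n')e^{-a(n'-b)}\Big)\sum_{j<b}e^{-a(b-j)}\|u_j\| .
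\end{equation*}
The sum in parentheses is at most $e^{-a(n-b)}W(R_{I_1}G_I)$. By \eqref{glue1} and \eqref{long}, this is at most $CN^{10}e^{-cN}$. The columns to the right of $I$ are treated by reflection.
\end{proof}

Put $I_0=[-N,N]$, $I_+=(N,4N]$ and $I_-=[-4N,-N)$.

\begin{lemma}\label{double}
For almost every $\alpha$ and all sufficiently large $N$,
\begin{equation}\label{sep}
\dist(\Sigma_{I_0},\Sigma_{I_+}\cup\Sigma_{I_-})>2N^{-10}.
\end{equation}
\end{lemma}

\begin{proof}
Restrict $\alpha$ to a unit interval $[\alpha_0,\alpha_0+1]$. For an interval $J\subset[-4N,4N]$, the operator $K_J$ has compact resolvent and depends on $\alpha$ through the bounded term $\alpha X_1$. By \cite[Theorem VII.3.9]{Kato}, its eigenvalues are enumerated by real analytic functions $\lambda(\alpha)$. The derivative $\lambda'$ is the expectation of $X_1$ in an eigenvector, so $\min J\leq\lambda'\leq\max J$.

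Suppose \eqref{sep} fails. Then there are $J\subset I_0$ and $\tilde J\subset I_\pm$ with eigenvalue branches $\lambda$ and $\tilde\lambda$ such that
\begin{equation}\label{close}
|\lambda(\alpha)-\tilde\lambda(\alpha)|\leq2N^{-10}.
\end{equation}
Since the spectra are periodic, we may take both values in $[-1,2]$. A branch that visits $[-1,2]$ lies in $[-1-4N,2+4N]$ at $\alpha_0$. By Lemma \ref{apriori}, there are at most $CN^2$ such branches for each interval. This leaves at most $CN^8$ choices of $J,\tilde J,\lambda,\tilde\lambda$.

For each choice, $\lambda'-\tilde\lambda'$ has constant sign and modulus at least one. So \eqref{close} holds on a set of measure at most $4N^{-10}$. Thus \eqref{sep} fails on a set of measure at most $CN^{-2}$, and the Borel--Cantelli lemma applies.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{mainthm}]
Almost every $\alpha$ is Diophantine, has $v_\infty=0$, and satisfies the conclusion of Lemma \ref{double}. Fix such an $\alpha$, and let $u\neq0$ be a solution at some energy $E$.

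If $\dist(E,\Sigma_{I_0})\geq N^{-10}$ for infinitely many $N$, then \eqref{poisson} with $I=I_0$ and Lemma \ref{shnol}(b) give $u_n=0$ for every $n$. So $\dist(E,\Sigma_{I_0})<N^{-10}$ for all large $N$. By \eqref{sep}, Lemma \ref{nonres} then applies to $I_+$ and $I_-$. Taking $|n|\in\{2N,2N+1\}$, we find that $\|u_n\|$ decays exponentially in $|n|$. Together with Lemma \ref{shnol}(c), this shows that $u(x)$ decays exponentially in $|x|$. In particular, $E$ is an eigenvalue.

There are only countably many eigenvalues, so $K$ has pure point spectrum by Lemma \ref{shnol}(a). Every eigenfunction is a solution, and hence decays exponentially.

By \eqref{cov}, $S^k$ maps the eigenspace at $E$ unitarily onto the eigenspace at $E+k\cdot F$. The numbers $k\cdot F$ are distinct, since $\alpha$ is irrational. Choose one eigenvalue in each class modulo $\alpha\Z+\Z$, and an orthonormal basis in each of the chosen eigenspaces. Call all these vectors $\varphi_j$. Then $\{S^k\varphi_j\}$ is an orthonormal basis of $\ell^2(\Z^2;\C^m)$. Since $|(S^k\varphi_j)(x)|=|\varphi_j(x-k)|$, Parseval's identity at the origin gives
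\begin{equation*}
m=\sum_j\sum_k|\varphi_j(-k)|^2=\sum_j1 .
\end{equation*}
So there are exactly $m$ vectors $\varphi_j$. Finally,
\begin{equation*}
\|e^{-itK}(x,y)\|\leq\sum_{j=1}^m\sum_{k\in\Z^2}|\varphi_j(x-k)|\,|\varphi_j(y-k)|\leq Ce^{-\gamma|x-y|}.\qedhere
\end{equation*}
\end{proof}

\section{Proof of Corollaries \ref{floquet} and \ref{hof}}

Identify $L^2(\T^2;\C^m)$ with $\ell^2(\Z^2;\C^m)$ by Fourier series. Multiplication by $A$ is a crystal, with $S_j$ the multiplication by $e^{i\theta_j}$. For $F=\omega$ we have $K=-i\omega\cdot\partial_\theta+A$. The eigenfunctions $\varphi_1,\dots,\varphi_m$ of Theorem \ref{mainthm} are analytic functions of $\theta$. Let $\Phi$ be the matrix with these columns, and let $A_0=\operatorname{diag}(E_1,\dots,E_m)$. Orthonormality of the functions $e^{ik\cdot\theta}\varphi_j$ says that all Fourier coefficients of $\Phi^*\Phi-1$ vanish. So $\Phi$ takes values in $U(m)$. The eigenvalue equations read
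\begin{equation*}
-i\omega\cdot\partial_\theta\Phi+A\Phi=\Phi A_0,
\end{equation*}
which means that $\Phi(\theta+t\omega)e^{-itA_0}$ solves \eqref{ode}. This proves Corollary \ref{floquet}.

The hopping part of the operator in Corollary \ref{hof} is a crystal with $m=1$, $\chi_1(x)=-\beta x_2$ and $\chi_2=0$. So Theorem \ref{mainthm} applies, and the eigenvalues $E_1+k\cdot F$ are distinct. \qed

\appendix
\section{Proof of Lemma \ref{shnol}}

\begin{proof}
Part (a) is Shnol's theorem, see \cite{Han} for long range operators. We recall the argument. Fix a standard basis vector $f_0$, with spectral measure $\nu$. For each standard basis vector $f$, let $u_E(f)$ be the density with respect to $\nu$ of the measure $\Delta\mapsto\langle f,1_\Delta(K)f_0\rangle$. Then $u_E(f_0)=1$ and $\int|u_E(f)|^2d\nu\leq1$. Regarding $u_E$ as a function on $\Z^2$, we get
\begin{equation*}
\int\sum_x(1+|x|)^{-3}|u_E(x)|^2\,d\nu(E)<\infty .
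\end{equation*}
So $u_E$ is polynomially bounded for $\nu$-almost every $E$. The coefficients of $Kf$ in the standard basis are summable. Expanding $\langle Kf,1_\Delta(K)f_0\rangle$ therefore gives $Ku_E=Eu_E$ for $\nu$-almost every $E$.

For (b) and (c), write the equation as
\begin{equation}\label{eq}
(\alpha x_1+x_2-E)u(x)=-(Hu)(x).
\end{equation}
Constants may now depend on $u$ and $E$. Let $\langle s\rangle=1+|s|$, and suppose that $|u(x)|\leq C\langle x_1\rangle^p\langle x_2\rangle^q$ for some real $p,q$. By \eqref{decay}, $Hu$ obeys a bound of the same form. Since $\langle x_2\rangle\leq C\langle x_1\rangle\langle\alpha x_1+x_2-E\rangle$, equation \eqref{eq} improves the bound to $|u(x)|\leq C\langle x_1\rangle^{p+1}\langle x_2\rangle^{q-1}$. After finitely many steps $q\leq-2$, which gives (b).

Let $u$ be bounded. Put $d(x)=|\alpha x_1+x_2-E|$ and $c=a/(2+2|\alpha|)$. For $T>0$ let $w(x)=e^{c\min(d(x),T)}$ and $s=\sup_xw(x)|u(x)|<\infty$. Then $w(x)\leq e^{a|x-y|/2}w(y)$, so \eqref{decay} and \eqref{eq} give
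\begin{equation*}
d(x)w(x)|u(x)|\leq C_1s,
\end{equation*}
with $C_1$ independent of $T$. Thus $w|u|\leq s/2$ wherever $d\geq2C_1$. It follows that $s\leq e^{2cC_1}\sup|u|$. Letting $T\to\infty$ proves (c).
\end{proof}

\end{document}
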